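\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.6cm]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\CH}{\mathcal{H}}
\newcommand{\CK}{\mathcal{K}}
\newcommand{\CN}{\mathcal{N}}
\newcommand{\CR}{\mathcal{R}}
\newcommand{\CU}{\mathcal{U}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sE}{\mathsf{E}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\sll}{\mathfrak{sl}}
\newcommand{\al}{\alpha}
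\newcommand{\la}{\lambda}
\newcommand{\vac}{\left|0\right\rangle}
\newcommand{\tom}{\widetilde{\omega}}
\newcommand{\tH}{\widetilde{H}}
\newcommand{\Qres}{Q_{\mathrm{res}}}
\DeclareMathOperator{\res}{Res}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\en}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Hol}{Hol}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\specm}{Specm}

\begin{document}

\begin{center}
{\LARGE\bfseries Pseudo-trace functions and modular invariance\\
for quasi-lisse vertex algebras\par}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\vspace*{5mm}

\noindent
{\small\textbf{Abstract.}
We describe the genus-one conformal blocks of a quasi-lisse vertex algebra, twisted by arbitrary line bundles of degree zero, with no rationality hypothesis. We show that the relevant category of modules has a finitely generated projective generator, and that pseudo-trace functions give an isomorphism from the space of (twisted) traces on its endomorphism algebra onto the space of conformal blocks. This removes stable rationality from the modular invariance theorem of Arakawa, van Ekeren and Li, and covers the line bundles excluded there. For the trivial bundle it extends theorems of Miyamoto and of Gui and Zhang from lisse to quasi-lisse vertex algebras. We also show that a quasi-lisse vertex algebra is stably quasi-lisse with respect to every current.}

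\section{Introduction}

By a theorem of Zhu \cite{Z}, every genus-one conformal block of a lisse and rational vertex algebra is a linear combination of trace functions on irreducible modules. Arakawa, van Ekeren and Li \cite{AEL} have carried this theorem over to a class of quasi-lisse vertex algebras. Given a conformal vertex algebra $(V,\omega)$ with central charge $c$ and a current $h\in V_1$, they attach to each point $(\al,\tau)$ of $B=\C\times\CH$ a space $\CC(\al,\tau)$ of \emph{charged conformal blocks}. Here $\tau$ is the modulus of an elliptic curve and $\al$ specifies a line bundle of degree zero on it.

Suppose that $V$ is strongly generated by finitely many vectors, whose charges ($h_0$-eigenvalues) have absolute value at most $N$, where $N\geq1$. Suppose also that $V$ is \emph{stably quasi-lisse}: the quotient $R_V^h$ of Zhu's Poisson algebra by the ideal generated by the vectors of nonzero charge has finitely many symplectic leaves. Under a further semisimplicity hypothesis, called \emph{stable rationality}, it is shown in \cite{AEL} that the functions
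\[
S_W(u,\al,\tau)=\tr_W u_0\,y^{h_0}q^{L_0-c/24},\qquad y=e^{2\pi i\al},\quad q=e^{2\pi i\tau},
\]
attached to the irreducible stable modules $W$ span $\CC(\al,\tau)$ at each point of the domain
\[
B^+=\{(\al,\tau)\mid 0<-N\im(\al)<\im(\tau)\}.
\]

In this article we dispense with the semisimplicity hypothesis. The conclusion has to change, since the $S_W$ already fail to span for $L_{-2}(D_4)$. We must allow Jordan blocks and, in general, infinite dimensional weight spaces; see Section~\ref{sec:examples}. Call a $V$-module \emph{generalised stable} if $L_0$ and $h_0$ act locally finitely, the real parts of the eigenvalues of $L_0$ are bounded below, and on each generalised $L_0$-eigenspace the real parts of the eigenvalues of $h_0$ are bounded above. We begin with the structure of this category.

\begin{thm}\label{thm:1}
Let $(V,\omega,h)$ be finitely strongly generated and stably quasi-lisse; the latter condition holds for every current $h$ if $V$ is quasi-lisse. Then the category of generalised stable $V$-modules has a finitely generated projective generator $P$, and is equivalent to the category of modules over $\sE=\en_V(P)^{\mathrm{op}}$. Each generalised weight space of $P$ is a finitely generated projective right $\sE$-module. If $R_V^h$ is finite dimensional, then so are $\sE$ and these weight spaces.
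\end{thm}

A symmetric linear functional $\phi\in(\sE/[\sE,\sE])^*$ therefore gives a Hattori--Stallings trace $\tr^\phi$ on each weight space of $P$, and we may form the \emph{pseudo-trace function}
\begin{equation}\label{eq:intro}
S_\phi(u,\al,\tau)=\tr_P^\phi\,u_0\,y^{h_0}q^{L_0-c/24}.
\end{equation}
Let $B^\circ\supset B^+$ be the set of points of $B$ such that $\beta\al\notin\Z+\Z\tau$ for every nonzero charge $\beta$ of a strong generator. The following is our main result.

\begin{thm}\label{thm:2}
Let $(V,\omega,h)$ be as in Theorem~\ref{thm:1}. The series $S_\phi$ converge on $B^+$ to flat sections of the bundle of charged conformal blocks, and for each $(\al,\tau)\in B^+$ the map
\[
(\sE/[\sE,\sE])^*\longrightarrow\CC(\al,\tau),\qquad \phi\longmapsto S_\phi(-,\al,\tau),
\]
is an isomorphism. The $S_\phi$ continue analytically along every path in $B^\circ$, and the local system spanned by their continuations is invariant under the Jacobi group $SL_2(\Z)\ltimes\Z^2$.
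\end{thm}

If the stable Zhu algebra of \cite{AEL} is finite dimensional and semisimple, we recover the spanning theorem of that paper (Corollary~\ref{cor:ordinary}). Outside $B^\circ$, and in particular at the trivial line bundle, the dimension of $\CC(\al,\tau)$ can change, and \cite{AEL} gives no description in terms of modules. Our method applies at these points too.

\begin{thm}\label{thm:3}
Let $V$ be a finitely strongly generated quasi-lisse conformal vertex algebra.
\begin{enumerate}
\item The category of $V$-modules on which $L_0$ acts locally finitely, with real parts of eigenvalues bounded below, has a finitely generated projective generator $P$. For every $\tau\in\CH$, the assignment $\phi\mapsto\tr_P^\phi u_0q^{L_0-c/24}$ is an isomorphism from the space of symmetric linear functionals on $\en_V(P)^{\mathrm{op}}$ onto the space of ordinary conformal blocks on the elliptic curve of modulus $\tau$.
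\item Let $h$ be a current and $(\al,\tau)$ any point of $B$. Write $\al=\eta-\xi\tau$ with $\xi,\eta\in\R$. Then pseudo-trace functions identify $\CC(\al,\tau)$ with the space of $e^{2\pi i\eta h_0}$-twisted traces on $\en_V(P)^{\mathrm{op}}$, for a projective generator $P$ of a category $\OO$ of $V$-modules defined in Section~\ref{sec:modules}. If $\xi$ is rational, one may take for $\OO$ the category in part 1 with $L_0$ replaced by $L_0-\xi h_0$.
\end{enumerate}
\end{thm}

The isomorphisms in Theorems~\ref{thm:2} and~\ref{thm:3} are instances of a single statement, Theorem~\ref{thm:main}, which allows any number of commuting currents.

The proof has two main steps. The first is to show that finiteness of the number of symplectic leaves forces the relevant Zhu algebra to have finite dimensional \emph{centre}. The algebra itself may be infinite dimensional, but this weaker property is enough to construct $P$. The second step replaces Zhu's procedure of subtracting trace functions one at a time. We expand a flat section in a logarithmic series and show that every coefficient lies in Haisheng Li's regular representation \cite{Li}. Ellipticity of the two-point functions then says exactly that the coefficients fit together into a trace on the projective modules.

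Pseudo-trace functions were introduced by Miyamoto \cite{Miy}, who used them to prove modular invariance for lisse vertex algebras; see \cite{Huang} for the extension to intertwining operators. The form \eqref{eq:intro} goes back to Arike and Nagatomo \cite{AN}. For lisse $V$ the isomorphism in Theorem~\ref{thm:3}(1) was conjectured by Gainutdinov and Runkel \cite{GR} and proved by Gui and Zhang \cite{GZ}; see also Steffen \cite{St}. The proof in \cite{GZ} also involves the regular representation and symmetric functionals on a large algebra, but it rests on a sewing-factorisation theorem for lisse vertex algebras, which we do not use. Our treatment of the algebra of modes is in the spirit of \cite{MNT}, and shifted gradings $L_0-\xi h_0$ were applied to modularity in \cite{AE}.

Less is known outside the lisse case. Arakawa and Kawasetsu \cite{AK} proved that the ordinary genus-one blocks of a quasi-lisse vertex algebra are finite dimensional. Shan, Yan and Zhu \cite{SYZ} have recently studied the coinvariants over the Weierstrass family, together with their connection, monodromy and singular fibres; the basis of trace functions given there is for the rational lisse case. Pseudo-traces for the Heisenberg and Virasoro vertex algebras are constructed in \cite{BBOY}. In physics, the modular differential equations of quasi-lisse vertex algebras and their logarithmic solutions are studied in \cite{BR}, and a relation between torus correlators and twisted traces on Zhu algebras appears in \cite{Ded}. The introduction of \cite{AEL} anticipates an extension to non-rational vertex algebras, and Section 4 of that paper leaves open whether quasi-lisse implies stably quasi-lisse. Our proofs do not depend on the results of \cite{AEL}, \cite{Miy} or \cite{GZ}.

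\section{Elliptic functions, line bundles, and formal sections}

We write $\N=\Z_{\geq0}$, and $\CH$ and $\DD$ for the upper half plane and the open unit disc. Fix $\ell\geq0$, and put $Q=\Z^\ell$ and $B=\C^\ell\times\CH$. For $(\al,\tau)\in B$, $n\in\Z$ and $\beta\in Q$ we set
\[
q=e^{2\pi i\tau},\qquad y^\beta=e^{2\pi i\beta\cdot\al},\qquad \sigma_{n,\beta}=q^{-n}y^\beta .
\]
Throughout, $x=e^z$. A function of $x$ is identified with its Laurent expansion at $z=0$, and $f'=\partial_zf$. Our $z$ is $2\pi i$ times the coordinate used in \cite{AEL}.

\subsection{Sections of line bundles}

The functions
\[
\vartheta(x)=\prod_{n\geq0}(1-q^nx)(1-q^{n+1}x^{-1}),\qquad
\zeta(x)=\frac{\vartheta'}{\vartheta}=\frac{x}{x-1}+\sum_{n\geq1}\frac{q^n}{1-q^n}(x^{-n}-x^n)
\]
satisfy $\vartheta(qx)=-x^{-1}\vartheta(x)$ and $\zeta(qx)=\zeta(x)-1$.

Let $U$ be a point or a connected open subset of some $\C^r$, equipped with an affine linear map to $B$. A \emph{section of charge $\beta$} over $U$ is a function $f$ such that $\vartheta^kf$ is holomorphic on $\C^\times\times U$ for some $k$, and $f(qx)=y^\beta f(x)$.

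\begin{lemma}\label{lem:sections}
Let $t\in U$.
\begin{enumerate}
\item Every section of charge $\beta$ over $t$ extends to a section over $U$.
\item If $F\in\C(\!(z)\!)$ and $\res_zfF=0$ for all sections $f$ of charge $\beta$ over $t$, then $F$ is a section of charge $-\beta$ over $t$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\vartheta^kf=\sum g_nx^n$ with $k\geq1$. The functional equation reads $g_{n+k}=(-1)^kq^ny^{-\beta}g_n$. Keeping $g_0,\dots,g_{k-1}$ constant, we obtain a series which converges on $\C^\times\times B$. This proves (1). Part (2) is the strong residue theorem, a form of Serre duality; see \cite[Section 9.2]{FBZ}.
\end{proof}

Call $\beta$ \emph{resonant} if $\sigma_{n,\beta}$ is identically $1$ on $U$ for some $n$. The resonant charges form a subgroup $\Qres\subset Q$. We define \emph{standard sections} $e_{\beta,k}$, normalised to have leading term $z^{-k}$, for $k$ in a set $\Pi_\beta$.

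If $\sigma_{n,\beta}\equiv1$, then $\Pi_\beta=\{0,2,3,\dots\}$, $e_{\beta,0}=x^n$, and $e_{\beta,k}$ is a multiple of $x^n\zeta^{(k-1)}$ for $k\geq2$. If $\beta$ is not resonant, then $\Pi_\beta=\{1,2,3,\dots\}$ and $e_{\beta,k}$ is a multiple of $\Psi_\beta^{(k-1)}$, where
\begin{equation}\label{eq:Psi}
\Psi_\beta(x)=\frac{x}{x-1}+\sum_{n\leq0}\frac{\sigma_{n,\beta}}{1-\sigma_{n,\beta}}x^n+\sum_{n>0}\frac{1}{1-\sigma_{n,\beta}}x^n
\end{equation}
is the twisted Weierstrass function (compare \cite{MTZ}). It is defined at the points where no $\sigma_{n,\beta}$ equals $1$. Its coefficient of $x^n$ is $\sigma_{n,\beta}/(1-\sigma_{n,\beta})$ on the annulus $|q|<|x|<1$, and is $1/(1-\sigma_{n,\beta})$ on $1<|x|<|q|^{-1}$. Hence it continues to a section of charge $\beta$. By Riemann--Roch, the standard sections form a basis of the sections of charge $\beta$ over each point at which they are defined.

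\subsection{Sectors and formal sections}

Let $K=\C[x^{\pm1},(x-1)^{-1}]\subset\C(\!(z)\!)$. We write $\sum f_n^\infty x^n$ and $\sum f^0_nx^n$ for the expansions of $f\in K$ at $x=\infty$ and $x=0$. For $f,F\in K$ the residue theorem gives
\begin{equation}\label{eq:residue}
\res_zfF=\sum_{n\in\Z}\bigl(f_n^\infty F^\infty_{-n}-f^0_nF^0_{-n}\bigr).
\end{equation}
Conversely, if $F\in\C(\!(z)\!)$, $F^\infty\in\C(\!(x^{-1})\!)$ and $F^0\in\C(\!(x)\!)$ satisfy \eqref{eq:residue} for all $f\in K$, then they are the expansions of one element of $K$. This is the strong residue theorem on $\mathbb{P}^1$.

\begin{defn}
A \emph{sector} is a map $U=\CH^r\to B$, $r\geq1$, of the form
\[
\tau=\sum_{j=1}^rd_jt_j,\qquad \al=\eta-\sum_{j=1}^rt_j\xi_j,\qquad\text{where } d_j\in\Z_{>0},\ \xi_j\in\Z^\ell,\ \eta\in\R^\ell .
\]
We put $s_j=e^{2\pi it_j}$, $\log s_j=2\pi it_j$ and $\chi(\beta)=e^{2\pi i\beta\cdot\eta}$, so that
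\[
\sigma_{n,\beta}=\chi(\beta)s^{\deg(n,\beta)},\qquad \deg(n,\beta)=(-nd_j-\beta\cdot\xi_j)_{j=1}^r\in\Z^r .
\]
The \emph{height} of $\la\in\C^r$ is $\hgt\la=\sum_j\la_j$. A charge $\beta$ is \emph{small} if $\deg(n,\beta)\in\N^r\cup-\N^r$ for every $n$.
\end{defn}

Fix a sector. For a vector space $W$, let $\CN(W)$ be the space of formal series $\sum_{\la\in\C^r}w_\la s^\la$, where the $w_\la\in W[\log s_1,\dots,\log s_r]$ have bounded degree and vanish outside a finite union of sets $\la+\N^r$. Multiplication by a nonzero Laurent polynomial in $s$ is injective on $\CN(W)$, as one sees from the lexicographically least term in each coset of $\Z^r$.

A \emph{formal section of charge $\beta$} is a series $f\in\CN(K)$ such that
\begin{equation}\label{eq:formal}
f^0_n=\sigma_{n,\beta}\,f_n^\infty\qquad\text{for all $n\in\Z$}.
\end{equation}

\begin{lemma}\label{lem:formal}
\begin{enumerate}
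\item For each $\beta$ there is a Laurent polynomial $\delta_\beta(s)\neq0$ with the following properties. The $e_{\beta,k}$ are defined wherever $\delta_\beta\neq0$, the Laurent coefficients in $z$ of $\delta_\beta e_{\beta,k}$ lie in $\Hol(\DD^r)[s_1^{-1},\dots,s_r^{-1}]$, and the expansion of $\delta_\beta e_{\beta,k}$ in $s$ is a formal section of charge $\beta$. If $\beta$ is small or resonant, then $\delta_\beta=1$ and the coefficients lie in $\Hol(\DD^r)$.
\item If $f$ and $F$ are formal sections of opposite charges, then $\res_zfF=0$. If $F$ is a formal section of charge $0$, then $\res_z\zeta F=F_0^\infty$.
\item If $F\in\CN(\C(\!(z)\!))$ and $\delta F$ is a formal section for some Laurent polynomial $\delta(s)\neq0$, then $F$ is a formal section of the same charge.
\end{enumerate}
\end{lemma}

\begin{proof}
The series $\zeta$ satisfies \eqref{eq:formal} with $\beta=0$ for all $n\neq0$, while $\zeta_0^\infty=1$ and $\zeta_0^0=0$. This gives (1) for resonant $\beta$. For other $\beta$, let $\delta_\beta$ be the product of the $1-\sigma_{n,\beta}$ over the finitely many $n$ with $\deg(n,\beta)\notin\pm\N^r$. For each remaining $n$, either $\sigma_{n,\beta}$ is a constant different from $1$, or one of $\sigma_{n,\beta}^{\pm1}$ is a monomial of modulus less than $1$ on $\DD^r$. The corresponding coefficients in \eqref{eq:Psi} are thus holomorphic on $\DD^r$. For some $n_1$ and all large $|n|$ they equal $q^{|n|-n_1}$ times a locally uniformly bounded holomorphic function. So the series converges both analytically and $s$-adically, and (1) follows.

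Part (2) follows from \eqref{eq:residue}, because $\sigma_{n,\beta}\sigma_{-n,-\beta}=1$. For (3), use injectivity of multiplication by $\delta$, first on $\CN(\C(\!(z)\!)/K)$ and then on $\CN(\C)$.
\end{proof}

\section{Vertex algebras and charged conformal blocks}

\subsection{Vertex algebras and modules}

Let $(V,\omega)$ be a conformal vertex algebra whose conformal weights are integers bounded below. We fix commuting \emph{currents} $h^1,\dots,h^\ell$. These are primary vectors of weight $1$ whose zero modes act semisimply with integer eigenvalues, and which satisfy
\[
h^\al_{(n)}h^{\mu}=\delta_{n,1}\langle\al,\mu\rangle\vac\quad(n\geq0),\qquad\text{where } h^\al=\sum_i\al_ih^i,
\]
for a symmetric bilinear form $\langle\,,\rangle$ on $\C^\ell$. They define the charge grading $V=\bigoplus_{\beta\in Q}V^{(\beta)}$. We always assume that $V$ is strongly generated by finitely many vectors $u^i$, homogeneous for conformal weight and of charges $\beta_i$, and we call these the \emph{generators}.

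Put $Y[a,z]=Y(e^{zL_0}a,e^z-1)=\sum a_{[n]}z^{-n-1}$ and $\tom=\omega-\frac c{24}\vac$. By \cite[Section 4.2]{Z}, $(V,Y[\,,],\tom)$ is a conformal vertex algebra isomorphic to $(V,Y,\omega)$, by an isomorphism which fixes primary vectors. We denote its Virasoro modes by $L_{[n]}$. For $f\in\C(\!(z)\!)$ set
\[
a[f]=\res_zf(z)Y[a,z].
\]
If $a$ and $b$ are homogeneous and $f$ has leading term $z^{-k}$, then
\begin{equation}\label{eq:leading}
a[f]b=a_{(-k)}b+(\text{vectors of lower conformal weight}).
\end{equation}
We also have
\begin{equation}\label{eq:comm}
\bigl[a[f],b[\tilde f]\bigr]=\sum_{j\geq0}\frac1{j!}(a_{[j]}b)[f^{(j)}\tilde f],\qquad (L_{[-1]}a)[f]=-a[f'].
\end{equation}

By a module we mean a weak module. We use the modes $a_n=a_{(n+\Delta_a-1)}$, where $\Delta_a$ is the conformal weight, extended linearly in $a$. A module is thus a space $M$ with operators $a_n$ such that $a_nm=0$ for $n\gg0$, $\vac_n=\delta_{n,0}$, and
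\begin{equation}\label{eq:Bor}
(a[f]b)_k=\sum_{n\in\Z}\bigl(f_n^\infty\,a_nb_{k-n}-f_n^0\,b_{k-n}a_n\bigr)\qquad\text{for all $f\in K$}.
\end{equation}
Indeed, for $f=x^{m+1-\Delta_a}(x-1)^p$ we have $a[f]b=\sum_j\binom mja_{(p+j)}b$, and \eqref{eq:Bor} is the Borcherds identity.

The function $f=x^n\bigl(1-(1-x^p(x-1)^{-p})^p\bigr)$ is $O(x^{n+p})$ at $0$ and is $x^n+O(x^{n-p})$ at $\infty$. For $p\gg0$, \eqref{eq:Bor} gives $a_nb_kw=(a[f]b)_{n+k}w$. We thus have the well known fact that \emph{the submodule generated by a subspace $W$ is spanned by the vectors $b_kw$ with $w\in W$}.

\subsection{Charged conformal blocks}

\begin{defn}
A \emph{charged conformal block} at $(\al,\tau)\in B$ is a functional $\Phi\in V^*$ such that $\Phi(a[f]b)=0$ for all $\beta\in Q$, $a\in V^{(\beta)}$, $b\in V$, and all sections $f$ of charge $\beta$ over $(\al,\tau)$. These form a space $\CC(\al,\tau)$. A \emph{flat section} over $U$ is a family $S$ of blocks, parametrised by $U$, such that each $S(u)$ is holomorphic and
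\begin{equation}\label{eq:flat}
dS(u)=2\pi i\,S\bigl((d\tau\,\tom+h^{d\al})[\zeta]\,u\bigr).
\end{equation}
\end{defn}

For $\ell=1$ these are the blocks and the connection of \cite[Section 3.2]{AEL}, written in terms of $Y[\,,]$. For $\al=0$ we obtain Zhu's ordinary blocks.

Given a sector, put
\[
\tH_j=d_j\tom-h^{\xi_j},\qquad H_j=(\tH_j)_0=d_j(L_0-c/24)-h_0^{\xi_j},\qquad \partial_j=s_j\frac{\partial}{\partial s_j}.
\]
Then \eqref{eq:flat} becomes $\partial_jS(u)=S(\tH_j[\zeta]u)$, and formally $e^{2\pi ih_0^\al}q^{L_0-c/24}=e^{2\pi ih_0^\eta}s^H$. For $a\in V^{(\beta)}$ we put $\deg a_n=\deg(n,\beta)$ and $\hgt a_n=\hgt\deg a_n$. The operators $H_j$ commute, and $[H_j,a_n]=(\deg a_n)_j\,a_n$ on every module. Note that $\hgt a_n$ is a strictly decreasing function of $n$.

\section{Finiteness of charged conformal blocks}

A finitely generated Poisson algebra $R$ has \emph{finitely many leaves} if $\specm R$ is a finite disjoint union of smooth connected locally closed subvarieties whose tangent spaces are spanned by Hamiltonian vector fields. Let $R_V=V/V_{(-2)}V$ be Zhu's Poisson algebra, with product $a_{(-1)}b$ and bracket $a_{(0)}b$. Then $V$ is \emph{quasi-lisse} if $R_V$ has finitely many leaves.

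\begin{lemma}\label{lem:Poisson}
Let $R$ be a finitely generated Poisson algebra with finitely many leaves.
\begin{enumerate}
\item The space $R/\{R,R\}$ is finite dimensional.
\item The Poisson centre of every Poisson quotient of $R$ is finite dimensional.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) is a theorem of Etingof and Schedler \cite{ES}, in the form used in \cite{AK}.

For (2) we show that every finitely generated Poisson $R$-module $M$ has a finite dimensional space of invariants $\{m\mid\{R,m\}=0\}$. We use Noetherian induction on the annihilator of $M$. This is a Poisson ideal, so its minimal primes are Poisson \cite[Section 3.3]{Dix}, and some product of them kills $M$. Taking invariants is left exact, so we may assume that $M$ is killed by a Poisson prime $\mathfrak p$. The $R/\mathfrak p$-torsion of $M$ is a Poisson submodule, since $am=0$ implies $a^2\{b,m\}=0$, and its annihilator is larger than $\mathfrak p$. We may therefore assume that $M$ is torsion free over $R/\mathfrak p$.

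A dense open subset of $\specm R/\mathfrak p$ lies in one leaf, so Hamiltonian vector fields span its generic tangent space. Hence the fraction field $F$ of $R/\mathfrak p$ has Poisson centre $\C$. Consider a minimal $F$-linear relation $m_1+\sum_{i>1}a_im_i=0$ among invariants. Bracketing with $R$ shows that the $a_i$ are Poisson central, hence constant. So the space of invariants has dimension at most $\dim_FF\otimes_RM$.
\end{proof}

For a subgroup $Q'\subset Q$, let $R_V(Q')$ be the quotient of $R_V$ by the commutative algebra ideal generated by the components of charge outside $Q'$. Equivalently, this ideal is generated by the $u^i$ with $\beta_i\notin Q'$. It is stable under brackets with the subalgebra $\bigoplus_{\beta\in Q'}R_V^{(\beta)}$, which surjects onto the quotient. So $R_V(Q')$ is a $Q$-graded Poisson algebra. Following \cite{AEL}, we call $V$ \emph{stably quasi-lisse} if $R_V^h=R_V(0)$ has finitely many leaves.

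\begin{prop}\label{prop:fixed}
Let $Q''\subset Q'$ be subgroups of $Q$. If $R_V(Q')$ has finitely many leaves, then so does $R_V(Q'')$. In particular a quasi-lisse vertex algebra is stably quasi-lisse for every choice of currents.
\end{prop}

\begin{proof}
The torus $T=\Hom(Q,\C^\times)$ acts on $R=R_V(Q')$ by Poisson automorphisms. It has no nontrivial finite quotient, so it preserves each leaf $Z$. Let $G\subset T$ be the annihilator of $Q''$. Then $\specm R_V(Q'')$ is the fixed locus of $G$ in $\specm R$. As $G$ is reductive, $Z^G$ is smooth with tangent spaces $(T_pZ)^G$. For $p\in Z^G$, the map $R\to T_pZ$ given by Hamiltonian vector fields is $G$-equivariant and surjective, so it maps $R^G$ onto $(T_pZ)^G$. The finitely many connected components of the varieties $Z^G$ are therefore the leaves of $R_V(Q'')$.
\end{proof}

Given a sector, let $Q_0$ be the group of those $\beta$ with $\hgt\deg(n,\beta)=0$ for some $n$. It contains $\Qres$.

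\begin{defn}
A sector is \emph{adapted} to $V$ if the charges $\beta_i$ of the generators are small and $R_V(Q_0)$ has finitely many leaves.
\end{defn}

\begin{lemma}\label{lem:sectors}
\begin{enumerate}
\item Let $\ell=1$, let $N\geq1$ be an integer with $|\beta_i|\leq N$ for all $i$, and let $V$ be stably quasi-lisse. Then the \emph{standard sector} $\tau=t_1+Nt_2$, $\al=-t_2$ is adapted, and maps $\CH^2$ isomorphically onto $B^+$.
\item If $V$ is quasi-lisse, then every point of $B$ lies in the image of an adapted sector.
\end{enumerate}
\end{lemma}

\begin{proof}
In (1) we have $\deg(n,\beta)=(-n,-nN-\beta)$, so the $\beta_i$ are small. Moreover $Q_0=(N+1)\Z$ contains no nonzero $\beta_i$, so $R_V(Q_0)=R_V^h$.

For (2), write $\al=\eta-\tau\xi$ with $\xi,\eta\in\R^\ell$. Consider the set of $\xi'\in\R^\ell$ such that $n+\beta_i\cdot\xi'$ and $n+\beta_i\cdot\xi$ have the same sign (positive, negative or zero) for all $n$ and $i$. It is a relatively open rational polyhedron containing $\xi$. Hence $\xi=\sum p_j\xi_j/d_j$ for some rational points $\xi_j/d_j$ of this set, with $p_j>0$ and $\sum p_j=1$. If $\xi$ is rational we may take $r=1$. The resulting sector sends the point $t_j=p_j\tau/d_j$ to $(\al,\tau)$. The $\beta_i$ are small by construction, and Proposition~\ref{prop:fixed} applies to $R_V(Q_0)$.
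\end{proof}

Let $B^\circ\subset B$ be the connected open set on which $\beta_i\cdot\al\notin\Z+\Z\tau$ for every $\beta_i\neq0$. In this section and the next we consider two situations:
\begin{itemize}
\item[(I)] $U=\CH^r$ is an adapted sector, and $\CA=\Hol(\DD^r)$;
\item[(II)] $V$ is stably quasi-lisse, $U=B^\circ$ (so that $\Qres=0$), and $\CA=\Hol(B^\circ)$.
\end{itemize}
In both, the Laurent coefficients of $\zeta$ and of the $e_{\beta_i,k}$ lie in $\CA$. Let $J_0\subset\CA\otimes V$ be the $\CA$-span of the vectors $u^i[e_{\beta_i,k}]b$.

\begin{prop}\label{prop:finite}
In situations \textup{(I)} and \textup{(II)}, the $\CA$-module $(\CA\otimes V)/J_0$ is generated by finitely many vectors $v_1,\dots,v_m\in V$.
\end{prop}

\begin{proof}
We first check that $V_{(-2)}V$ equals $C'=\sum_i\sum_{k\geq2}u^i_{(-k)}V$. Clearly $C'\subset V_{(-2)}V$. Consider vectors $a_{(-n)}b$ of a fixed conformal weight, where $n\geq2$ and $a$ is a monomial in the generators. Here $n$ is bounded, since conformal weights are bounded below. We show that $a_{(-n)}b\in C'$ by descending induction on $n$, and then by induction on the length of $a$. If $a=u_{(-k)}v$ with $u$ a generator, then
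\[
a_{(-n)}b=\sum_{j\geq0}(-1)^j\binom{-k}{j}\Bigl(u_{(-k-j)}v_{(-n+j)}b-(-1)^kv_{(-k-n-j)}u_{(j)}b\Bigr).
\]
All terms lie in $C'$, except possibly $u_{(-1)}v_{(-n)}b$ when $k=1$. This term equals $v_{(-n)}u_{(-1)}b+\sum_j(-1)^j(u_{(j)}v)_{(-n-1-j)}b$, which lies in $C'$ by induction.

Now let $C=\sum_i\sum_{k\in\Pi_{\beta_i}}u^i_{(-k)}V$ and $R=R_V(\Qres)$. By what we have just shown, $V/C=R/\sum_{\beta_i\in\Qres}\{u^i,R\}$. These $u^i$ generate $R$, and $\{ab,v\}=\{a,bv\}+\{b,av\}$, so $V/C=R/\{R,R\}$. This space is finite dimensional by Proposition~\ref{prop:fixed} and Lemma~\ref{lem:Poisson}. Let $v_1,\dots,v_m$ be homogeneous vectors spanning it. By \eqref{eq:leading}, a homogeneous element of $C$ is congruent modulo $J_0$ to an $\CA$-linear combination of vectors of lower weight. Induction on the weight finishes the proof.
\end{proof}

\section{Flat sections and their expansions}

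\subsection{Integrability of the connection}

Versions of the next result appear in \cite[Section 6]{AEL} and, for $\ell=0$, in \cite{SYZ}. We give a proof, since we also need it on sectors which lie outside $B^\circ$.

\begin{prop}\label{prop:bundle}
In situations \textup{(I)} and \textup{(II)}, the spaces $\CC(\al,\tau)$ form a holomorphic vector bundle of finite rank over $U$, and \eqref{eq:flat} defines an integrable connection on it. In particular, on an adapted sector every block at a point extends uniquely to a flat section over $\CH^r$.
\end{prop}

\begin{proof}
Let $J\subset\Hol(U)\otimes V$ be the span of all $a[f]b$, with $a\in V^{(\beta)}$ and $f$ a section of charge $\beta$ over $U$. For a constant vector field $\partial$ on $U$ put
\[
D=\partial+(\nu\tom+h^\mu)[\zeta],\qquad \nu=2\pi i\,\partial\tau,\quad\mu=2\pi i\,\partial\al .
\]
Equation \eqref{eq:flat} says that $\partial\circ S=S\circ D$. The derivatives of $\zeta$ in $z$ are sections of charge $0$, so \eqref{eq:comm} gives
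\[
D(a[f]b)\equiv a[\partial f-\zeta\tilde f]b\pmod J,\qquad \tilde f=\nu f'-(\beta\cdot\mu)f .
\]
Differentiating $f(qx)=y^\beta f(x)$ yields $(\partial f)(qx)=y^\beta(\partial f-\tilde f)(x)$. Also $(\zeta\tilde f)(qx)=y^\beta(\zeta\tilde f-\tilde f)(x)$. Hence $\partial f-\zeta\tilde f$ is a section of charge $\beta$, and $D$ preserves $J$. For two such operators, \eqref{eq:comm} and $\res_z\zeta\zeta'=0$ give
\[
[D_1,D_2]=h^{\nu_1\mu_2-\nu_2\mu_1}[\,q\partial_q\zeta-\zeta\zeta'\,].
\]
Under $x\mapsto qx$ both $q\partial_q\zeta$ and $\zeta\zeta'$ change by $-\zeta'$. Their difference is therefore a section of charge $0$, and $[D_1,D_2]$ has image in $J$.

By Proposition~\ref{prop:finite}, $(\Hol(U)\otimes V)/J=\Hol(U)^m/\CK$ for some submodule $\CK$. By Lemma~\ref{lem:sections}(1), the space of blocks at $t$ is dual to $\C^m/\CK(t)$. The operators $D$ lift to a connection on $\Hol(U)^m$ which preserves $\CK$, and whose curvature has image in $\CK$. Let $p$ be the maximal dimension of $\CK(t)$. The ideal generated by the $p\times p$ minors of $p$-tuples in $\CK$ is nonzero and stable under differentiation, so it has no common zero on the connected set $U$. Thus the $\CK(t)$ form a subbundle. The quotient bundle carries an integrable connection, and its dual is the bundle of blocks.
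\end{proof}

\subsection{Regularity}

From here to the end of Section~\ref{sec:traces} we fix an adapted sector. The following lemma is classical.

\begin{lemma}\label{lem:Frob}
Let $C_1,\dots,C_r$ be $m\times m$ matrices over $\Hol(\DD^r)$, and consider the system $\partial_jF=C_jF$. Every holomorphic solution on $\CH^r$ is the sum of a unique convergent series in $\CN(\C^m)$. Every formal solution in $\CN(\C^m)$ converges absolutely and locally uniformly on $\CH^r$.
\end{lemma}

\begin{proof}
Let the columns of $\Phi$ be a basis of the holomorphic solutions. The translations $t_j\mapsto t_j+1$ act by $\Phi\mapsto\Phi e^{2\pi iT_j}$ for commuting constant matrices $T_j$, so $\Phi s^{-T}$ is single valued on the punctured polydisc. By Gronwall's inequality it is $O(|s_1\cdots s_r|^{-k})$ on $\{0<|s_j|\leq\frac12\}$ for some $k$. The exponents of its Laurent series are thus bounded below, which gives the expansion. Uniqueness follows by separating the cosets of $\Z^r$ and the powers of the $\log s_j$ by means of the translations.

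For a formal solution we may assume that $F=\sum_{\gamma\in\N^r}F_\gamma s^{\la+\gamma}$. The $F_\gamma$ lie in a fixed finite dimensional space of polynomials in the $\log s_j$. Write $\sum_jC_j=\sum_\gamma C^\gamma s^\gamma$ and $L=\sum_j\partial/\partial\log s_j$. Then
\[
(\hgt\la+\hgt\gamma+L-C^0)F_\gamma=\sum_{\gamma'\neq0}C^{\gamma'}F_{\gamma-\gamma'} .
\]
Fix $0<\rho<1$ and let $f_n=\rho^n\sum_{\hgt\gamma=n}\|F_\gamma\|$. Since $\sum\|C^\gamma\|\rho^{\hgt\gamma}<\infty$, we obtain $f_n\leq\mathrm{const}\cdot n^{-1}\max_{i<n}f_i$ for large $n$. So $f_n$ is bounded, for every $\rho<1$.
\end{proof}

\begin{defn}\label{def:formalblock}
A \emph{formal flat section} is a series $S\in\CN(V^*)$ such that
\begin{enumerate}
\item for all $a\in V^{(\beta)}$ and $b\in V$, the series $S(Y[a,z]b)$ is a formal section of charge $-\beta$;
\item $\partial_jS(b)=S(Y[\tH_j,z]b)^\infty_0$ for all $j$ and all $b\in V$.
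\end{enumerate}
\end{defn}

Condition (1) is a form of Zhu's recursion formula. Given (1), condition (2) is equivalent to \eqref{eq:flat}, by Lemma~\ref{lem:formal}(2).

\begin{prop}\label{prop:formal}
Every formal flat section converges absolutely and locally uniformly on $\CH^r$. Summation is a bijection from formal flat sections to flat sections over $\CH^r$.
\end{prop}

\begin{proof}
Reduce the vectors $\tH_j[\zeta]v_i$ modulo $J_0$, using Proposition~\ref{prop:finite}. We obtain a system as in Lemma~\ref{lem:Frob}, which is satisfied by $(S(v_i))_i$ whenever $S$ kills $J_0$ and satisfies \eqref{eq:flat}, whether formally or analytically. In that case each $S(u)$ is a $\Hol(\DD^r)$-linear combination of the $S(v_i)$.

Let $S$ be a formal flat section. By Lemma~\ref{lem:formal}, $S(a[\delta_\beta e_{\beta,k}]b)=0$ for $a\in V^{(\beta)}$. In particular $S$ kills $J_0$, so it converges. If $f$ is a section of charge $\beta$ over $\CH^r$, then the holomorphic function $S(a[f]b)$ vanishes where $\delta_\beta\neq0$, hence everywhere. By Lemma~\ref{lem:sections}(1), the sum of $S$ is a block at every point.

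Conversely let $S$ be a flat section. By the first paragraph it has a unique expansion in $\CN(V^*)$. Let $a\in V^{(\beta)}$ and $F=S(Y[a,z]b)$. Choose functions $c_k$, almost all zero, such that the coefficient of $z^{-k}$ in $F-\sum c_ke_{-\beta,k}$ vanishes for all $k\in\Pi_\beta$. This is a unitriangular system with entries in $\Hol(\DD^r)$; it is diagonal if $\beta$ is not resonant. So the $c_k$ are sums of convergent series in $\CN(\C)$. By Lemma~\ref{lem:sections}(2), we have $F=\sum c_ke_{-\beta,k}$ wherever $\delta_{-\beta}\neq0$. Multiplying by $\delta_{-\beta}$ and expanding, we see that $\delta_{-\beta}F$ is a formal section of charge $-\beta$. By Lemma~\ref{lem:formal}(3), so is $F$.
\end{proof}

\section{Stable modules and the projective generator}\label{sec:modules}

\begin{defn}
Let $\OO$ be the category of $V$-modules $M$ on which $H_1,\dots,H_r$ act locally finitely, and whose weights $\la\in\C^r$ have $\re\hgt\la$ bounded below. We write $M=\bigoplus_\la M_\la$ for the decomposition into generalised eigenspaces of $H=(H_1,\dots,H_r)$.
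\end{defn}

Since the $\beta_i$ are small, a mode of a generator has degree in $\N^r\setminus\{0\}$, equal to $0$, or in $-\N^r\setminus\{0\}$, according as its height is positive, zero or negative.

\subsection{The centre of the Zhu algebra}

\begin{lemma}\label{lem:span}
Let $W$ be a subspace of a $V$-module which is stable under all $u^i_n$ of height $\leq0$. Then the submodule generated by $W$ is spanned by the vectors obtained from $W$ by applying products of modes $u_n^i$ of positive height.
\end{lemma}

\begin{proof}
Let $M'$ be the span in question, and let $V'=\{b\in V\mid b_kW\subset M'\text{ for all }k\}$. We must show that $V'=V$. Certainly $\vac\in V'$. Let $u$ be a generator, $n_0$ the least integer with $\hgt u_{n_0}\leq0$, and $f=x^{n_0}(x-1)^{-p}$ with $p\geq1$. For $b\in V'$ and $w\in W$,
\[
(u[f]b)_kw=\sum_{n<n_0}f_n^\infty u_nb_{k-n}w-\sum_{n\geq n_0}f_n^0b_{k-n}u_nw\ \in M' .
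\]
So $V'$ is stable under $u[f]$. By \eqref{eq:leading}, every monomial in the generators lies in $V'$ modulo vectors of lower conformal weight. Hence $V'=V$ by induction on the weight.
\end{proof}

For $M\in\OO$ let $\Omega(M)$ be the subspace killed by all modes $a_n$ of negative height. It is a sum of weight spaces $\Omega(M)_\la$, and by the commutator formula it is stable under the modes of height zero. For $a\in V^{(\beta)}$, let $o(a)$ be the mode of $a$ of height zero if $\beta\in Q_0$, and let $o(a)=0$ otherwise. The tensor algebra of $V$ acts on each $\Omega(M)$ through $o$. We let $\sA$ be its quotient by the common annihilator of all the $\Omega(M)$. This is the version of Zhu's algebra that we need.

\begin{prop}\label{prop:centre}
The algebra $\sA$ has an exhaustive filtration, bounded below, such that $\operatorname{gr}\sA$ is a Poisson quotient of $R_V(Q_0)$. The centre of $\sA$ is finite dimensional and contains $H_1,\dots,H_r$.
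\end{prop}

\begin{proof}
Let $a,b$ be homogeneous, let $n_0$ be the least integer with $\hgt a_{n_0}<0$, and let $f_p=x^{n_0}(x-1)^{-p}$ for $p\geq1$. We claim that on $\Omega(M)$
\[
o(a[f_p]b)=\delta_{p,1}\,o(a)o(b).
\]
Both sides are zero unless the total charge lies in $Q_0$. In that case apply \eqref{eq:Bor}. The terms $b_{k-n}a_n$ have $n\geq n_0$, and vanish on $\Omega(M)$. The terms $a_nb_{k-n}$ have $n\leq n_0-p$, and vanish unless $\hgt a_n=0$, which requires $p=1$ and $n=n_0-1$. This proves the claim. If $a$ and $b$ have charges in $Q_0$, then \eqref{eq:Bor} also gives $[o(a),o(b)]=o(a[x^{n_0-1}]b)$.

Thus $\sA=o(V)$, and we filter $\sA$ by the images of the spaces $V_{\leq\Delta}$. By \eqref{eq:leading}, the surjection $V\to\operatorname{gr}\sA$ kills $a_{(-2)}b$ and sends $a_{(-1)}b$ to the product. For charges in $Q_0$ it sends $a_{(0)}b$ to the bracket, and it kills the vectors of all other charges. This proves the first assertion. Symbols of central elements are Poisson central, so the centre of $\sA$ is finite dimensional by Lemma~\ref{lem:Poisson}(2).

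By Lemma~\ref{lem:span}, the submodule generated by $\Omega(M)_\la$ has weights in $\la+\N^r$. So a mode of height zero and nonzero degree kills $\Omega(M)$. Modes of degree zero commute with $H_j=o(\tH_j)$, which is therefore central.
\end{proof}

It follows that each $H_j$ satisfies a polynomial equation in $\sA$. Hence there are a finite set $\Sigma\subset\C^r$ and an integer $k_0$ such that, for all $M\in\OO$, the weights of $\Omega(M)$ lie in $\Sigma$ and $(H_j-\la_j)^{k_0}\Omega(M)_\la=0$.

\begin{prop}\label{prop:bounds}
Let $M\in\OO$. The weights of $M$ lie in $\Sigma+\N^r$, and $M$ is generated by the spaces $M_\la$ with $\la\in\Sigma$. Moreover $(H_j-\la_j)^{k_0|\Sigma|}M_\la=0$ for all $\la$ and $j$.
\end{prop}

\begin{proof}
Given a weight $\la$ of $M$, choose a weight $\mu\in\la-\N^r$ with $\re\hgt\mu$ minimal. Then $M_\mu$ is killed by the $u_n^i$ of negative height and is preserved by those of height zero. By Lemma~\ref{lem:span} it generates a submodule with weights in $\mu+\N^r$. Hence $M_\mu\subset\Omega(M)$ and $\mu\in\Sigma$. This proves the first claim. It also shows that a module in $\OO$ with no weight in $\Sigma$ is zero, which gives the second.

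The operator $N_j$ which acts on $M_\la$ as $H_j-\la_j$ is a $V$-module endomorphism, and $N_j^{k_0}$ kills the space $M_\mu$ just found. So if $M\neq0$, the submodule $N_j^{k_0}M$ has fewer weights in $\Sigma$ than $M$ has. The last claim follows by iteration.
\end{proof}

In particular $\OO$ is an abelian category closed under arbitrary direct sums.

\begin{cor}\label{cor:stable}
For the standard sector, $\OO$ is the category of generalised stable modules.
\end{cor}

\begin{proof}
Here $H_1=L_0-c/24$ and $H_2=NH_1-h_0$, so modules in $\OO$ are generalised stable by Proposition~\ref{prop:bounds}. A nonzero generalised stable module has a weight space killed by all $u^i_n$ with $n>0$, and by all $u_0^i$ with $\beta_i>0$. By Lemma~\ref{lem:span} it has a nonzero submodule in $\OO$. Now let $M$ be generalised stable, and let $M'$ be the sum of its submodules lying in $\OO$. Then $M'\in\OO$. The preimage in $M$ of a submodule of $M/M'$ lying in $\OO$ again lies in $\OO$. Hence $M/M'=0$.
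\end{proof}

\subsection{Projective modules}

\begin{prop}\label{prop:proj}
For each $\la\in\C^r$ there is a module $P(\la)\in\OO$, generated by a vector $p_\la$ of weight $\la$, such that evaluation at $p_\la$ gives $\Hom_V(P(\la),M)\cong M_\la$ for all $M\in\OO$. The module $P=\bigoplus_{\la\in\Sigma}P(\la)$ is a projective generator, and $\OO$ is equivalent to the category of modules over $\sE=\en_V(P)^{\mathrm{op}}$.
\end{prop}

\begin{proof}
Let $(M^\iota,m_\iota)$ run over the isomorphism classes of pairs consisting of a module in $\OO$ and a generating vector of weight $\la$. The bounds in Proposition~\ref{prop:bounds} do not depend on the module, so $\bigoplus_\mu\prod_\iota M^\iota_\mu$ is a $V$-module and lies in $\OO$. The submodule generated by $p_\la=(m_\iota)_\iota$ has the required property. The functor $\Hom_V(P,M)=\bigoplus_{\la\in\Sigma}M_\la$ is exact, commutes with direct sums, and kills no nonzero module. So $P$ is a compact projective generator, and the equivalence follows from Morita theory.
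\end{proof}

Call a product of modes of charge-homogeneous vectors a \emph{word}. A word has a degree and a charge. Let $\CU(\mu,\la)$ be the span of the words of degree $\mu-\la$, modulo those combinations which vanish on $M_\la$ for every $M\in\OO$. Elements of these spaces can be composed, and $X\mapsto Xp_\la$ identifies $\CU(\mu,\la)$ with $P(\la)_\mu$. In particular $\CU(\mu,\la)$ is spanned by single modes, and
\[
\sE=\bigoplus_{\la,\mu\in\Sigma}\CU(\mu,\la),\qquad P_\mu=\bigoplus_{\la\in\Sigma}\CU(\mu,\la).
\]
The spaces $\CU(\mu,\la)$ are graded by charge, this being the eigenspace decomposition for the commutators with the $h_0^i$. Let $g$ be the automorphism which acts by $\chi(\beta)$ in charge $\beta$.

The module $P(\la)$ is generated by its weight spaces with weights in $\Sigma$. So the identity of $\CU(\la,\la)$ is a finite sum
\begin{equation}\label{eq:dual}
1_\la=\sum_iX_iX_i^*,\qquad X_i\in\CU(\la,\mu_i),\quad X_i^*\in\CU(\mu_i,\la),\quad\mu_i\in\Sigma .
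\end{equation}
This says that $X_i\in P_\la$ and $X_i^*\in\Hom_{\sE}(P_\la,\sE)$ are dual bases. Thus $P_\la$ is a finitely generated projective right $\sE$-module.

\begin{prop}\label{prop:findim}
Suppose that $\sA$ is finite dimensional, as is the case if $R_V(Q_0)$ is. Then finitely generated modules in $\OO$ have finite dimensional weight spaces, and $\sE$ is finite dimensional.
\end{prop}

\begin{proof}
We may assume that $M\neq0$ is generated by a weight vector $m$. Let $\mu$ be a weight with $\re\hgt\mu$ minimal, so that $M_\mu\subset\Omega(M)$ and $\mu\in\Sigma$. Let $\pi$ be the projection onto $M_\mu$. The products of modes $u_n^i$ of negative height, applied to $m$, span a finite dimensional space $M'$. So $W=\sA\,\pi(M')$ is finite dimensional.

Let $V'=\{b\mid\pi(b_kM')\subset W\text{ for all }k\}$. It contains $\vac$. For a generator $u$, let $n_0$ be the least integer with $\hgt u_{n_0}<0$, and let $f=x^{n_0}(x-1)^{-p}$ with $p\geq1$. If $n\geq n_0$ then $u_nM'\subset M'$. If $n<n_0$ then either $\pi u_n=0$, or $u_n=o(u)$ and $\pi u_n=u_n\pi$. By \eqref{eq:Bor}, $V'$ is stable under $u[f]$. So $V'=V$ as in Lemma~\ref{lem:span}, and $M_\mu=W$.

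By Lemma~\ref{lem:span}, the submodule generated by $M_\mu$ has finite dimensional weight spaces. The quotient of $M$ by it has fewer weights in $\Sigma$, and we conclude by induction.
\end{proof}

Together with Proposition~\ref{prop:fixed} and Lemma~\ref{lem:sectors}(1), these results prove Theorem~\ref{thm:1}.

\section{Pseudo-trace functions and charged conformal blocks}\label{sec:traces}

\subsection{Pseudo-trace functions}

A \emph{$g$-twisted trace} on $\sE$ is a linear functional with $\phi(XZ)=\phi(Zg(X))$. If $\eta=0$ then $g=1$, and this is a symmetric linear functional. A \emph{trace family} is a family of functionals $\phi_\la$ on $\CU(\la,\la)$, for $\la\in\C^r$, such that
\begin{equation}\label{eq:family}
\phi_\la(XZ)=\phi_\mu(Zg(X))\qquad\text{for all } X\in\CU(\la,\mu),\ Z\in\CU(\mu,\la).
\end{equation}

\begin{lemma}\label{lem:family}
Restriction to $\la\in\Sigma$ is a bijection from trace families to $g$-twisted traces on $\sE$. Its inverse is given by $\phi_\la(Z)=\sum_i\phi(X_i^*Zg(X_i))$, in the notation of \eqref{eq:dual}.
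\end{lemma}

\begin{proof}
A twisted trace on $\sE$ vanishes on $\CU(\mu,\la)$ for $\mu\neq\la$, so it is the same thing as a family satisfying \eqref{eq:family} for $\la,\mu\in\Sigma$. The formula for $\phi_\la$ is forced by \eqref{eq:dual} and \eqref{eq:family}, and it returns $\phi$ when $\la\in\Sigma$. If $1_\mu=\sum_jZ_jZ_j^*$ is the decomposition \eqref{eq:dual} for $\mu$, then
\[
\phi_\la(XZ)=\sum_{i,j}\phi\bigl(X_i^*XZ_j\cdot Z_j^*Zg(X_i)\bigr)=\sum_{i,j}\phi\bigl(Z_j^*Z\,g(X_iX_i^*XZ_j)\bigr)=\phi_\mu(Zg(X)).\qedhere
\]
\end{proof}

For $g=1$ the functional $\phi_\la$ is the Hattori--Stallings trace $\tr^\phi$ on $P_\la$. In general we define the \emph{pseudo-trace function} of $\phi$ by
\begin{equation}\label{eq:pseudo}
S_\phi(u)=\sum_{\la}\phi_\la(u_0s^H)\quad\text{for } u\in V^{(0)},\qquad S_\phi(V^{(\beta)})=0\quad\text{for }\beta\neq0 .
\end{equation}
In weight $\la$, the operator $s^H$ means $s^\la\exp\sum_j(H_j-\la_j)\log s_j$. By Proposition~\ref{prop:bounds} we have $S_\phi\in\CN(V^*)$. For the standard sector, \eqref{eq:pseudo} is the series \eqref{eq:intro}.

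\begin{prop}\label{prop:isblock}
The series $S_\phi$ is a formal flat section, and the map $\phi\mapsto S_\phi$ is injective.
\end{prop}

\begin{proof}
Let $a\in V^{(\beta)}$ and $F=S_\phi(Y[a,z]b)$. We may assume that $b\in V^{(-\beta)}$, since other charges contribute zero. Put
\[
F^\infty_{-n}=\sum_\la\phi_\la(a_nb_{-n}s^H),\qquad F^0_{-n}=\sum_\la\phi_\la(b_{-n}a_ns^H).
\]
For fixed $\la$ the first summand vanishes for $n\ll0$, and the second for $n\gg0$. By \eqref{eq:Bor}, the identity \eqref{eq:residue} holds coefficientwise for all $f\in K$. Hence $F\in\CN(K)$, with the indicated expansions at $\infty$ and $0$. If $\gamma=\deg a_n$, then $s^Ha_n=s^\gamma a_ns^H$, and \eqref{eq:family} gives
\[
\phi_\la(a_nb_{-n}s^H)=\chi(\beta)\,\phi_{\la-\gamma}(b_{-n}s^Ha_n)=\sigma_{n,\beta}\,\phi_{\la-\gamma}(b_{-n}a_ns^H).
\]
So $F^\infty_{-n}=\sigma_{n,\beta}F^0_{-n}$, which is \eqref{eq:formal} for the charge $-\beta$. For $a=\tH_j$ we get $F_0^\infty=\sum_\la\phi_\la(H_jb_0s^H)=\partial_jS_\phi(b)$. Thus $S_\phi$ is a formal flat section.

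The logarithm-free coefficient of $s^\la$ in $S_\phi(u)$ is $\phi_\la(u_0)$, for $u\in V^{(0)}$. The space $\CU(\la,\la)$ is spanned by modes $u_n$ of degree zero, with $u\in V^{(\beta)}$. If $(n,\beta)\neq(0,0)$, such a mode is a multiple of its commutator with $L_0$ or with some $h_0^i$, and so it is killed by $\phi_\la$. Hence $S_\phi$ determines $\phi$.
\end{proof}

\subsection{The regular representation}

Let $\CR\subset V^*$ consist of the functionals $\psi$ with the following property: for each $a\in V$ there is an integer $m(a)$ such that, for all $b\in V$, the series $\psi(Y[a,z]b)$ lies in $K$ and has poles of order at most $m(a)$ at $x=0$ and $x=\infty$. For $\psi\in\CR$ define
\[
(a_n\cdot\psi)(b)=\psi(Y[a,z]b)^0_{-n},\qquad(\psi\cdot a_n)(b)=\psi(Y[a,z]b)^\infty_{-n}.
\]
The next result is, in substance, due to Haisheng Li \cite{Li}. We include a proof in our coordinates.

\begin{lemma}\label{lem:regular}
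Both families of operators preserve $\CR$. The left operators commute with the right operators, and they make $\CR$ a $V$-module.
\end{lemma}

\begin{proof}
Let $\psi\in\CR$ and $a,\tilde a,b\in V$, and put $\tilde x=e^w$. Choose $k\geq0$, depending only on $a$ and $\tilde a$, such that $(z-w)^k[Y[a,z],Y[\tilde a,w]]=0$. Choose $l\geq0$ such that $z^lY[a,z]b$ and $w^lY[\tilde a,w]b$ are power series. Then
\[
G=(x-\tilde x)^k(x-1)^l(\tilde x-1)^l\,\psi(Y[a,z]Y[\tilde a,w]b)
\]
lies in $\C[[z,w]]$, and is unchanged if the two fields are interchanged. Each coefficient of $G$ in $w$ is an element of $K$ regular at $x=1$. It is therefore a Laurent polynomial in $x$, with exponents between $-m(a)$ and $m(a)+k+l$. The same holds with the roles of the variables exchanged. Hence $G$ is a Laurent polynomial in $x$ and $\tilde x$ subject to both sets of bounds. Put
\[
\Gamma(x,\tilde x)=G\cdot(x-\tilde x)^{-k}(x-1)^{-l}(\tilde x-1)^{-l}.
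\]

The series $(a_n\cdot\psi)(Y[\tilde a,w]b)$ is the coefficient of $x^{-n}$ in the expansion of $\Gamma$ at $x=0$. Likewise $(\psi\cdot a_n)(Y[\tilde a,w]b)$ is the coefficient of $x^{-n}$ at $x=\infty$. In each case only the first $m(a)+|n|+1$ terms of the expansion of $(x-\tilde x)^{-k}$ can contribute. So these functions of $\tilde x$ lie in $K$, and their poles at $0$ and $\infty$ have order at most $m(\tilde a)+m(a)+|n|+k$. This bound is independent of $b$, so $\CR$ is preserved.

Now consider the coefficient of $x^{-n}\tilde x^{-p}$ in the Laurent expansions of $\Gamma$. In the region $|\tilde x|<|x|<1$ it is $(a_n\cdot\tilde a_p\cdot\psi)(b)$, and in $|x|<|\tilde x|<1$ it is $(\tilde a_p\cdot a_n\cdot\psi)(b)$. In $|x|<1<|\tilde x|$ it is both $((a_n\cdot\psi)\cdot\tilde a_p)(b)$ and $(a_n\cdot(\psi\cdot\tilde a_p))(b)$. So left and right operators commute.

Finally let $f\in K$. By associativity in $(V,Y[\,,])$ (see \cite[Section 3.2]{FBZ}), the series $\psi(Y[a[f]\tilde a,w]b)$ is the rational function $\res_{x=\tilde x}f(x/\tilde x)\Gamma(x,\tilde x)\,dx/x$. For $0<|\tilde x|<1$, write this residue as the difference of the integrals over a circle in $|\tilde x|<|x|<1$ and a circle in $|x|<|\tilde x|$. The result is
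\[
\sum_{n,p}\bigl(f_n^\infty\,a_n\cdot\tilde a_p\cdot\psi-f_n^0\,\tilde a_p\cdot a_n\cdot\psi\bigr)(b)\;\tilde x^{-n-p},
\]
which proves \eqref{eq:Bor}. Clearly $\vac_n\cdot\psi=\delta_{n,0}\psi$, and $a_n\cdot\psi=0$ for $n>m(a)$.
\end{proof}

We let words act on the right by $\psi\cdot(XZ)=(\psi\cdot X)\cdot Z$, and we put $\varepsilon(\psi)=\psi(\vac)$. The function $\psi(Y[a,z]\vac)$ has no pole at $x=1$, so its expansions at $0$ and $\infty$ agree. Thus $\varepsilon(a_n\cdot\psi)=\varepsilon(\psi\cdot a_n)$. Since left and right operators commute, induction on the length gives
\begin{equation}\label{eq:eps}
\varepsilon(X\cdot\psi)=\varepsilon(\psi\cdot X)\qquad\text{for all words $X$ and all $\psi\in\CR$}.
\end{equation}

\subsection{Exhaustion by pseudo-trace functions}

\begin{prop}\label{prop:exhaust}
Every formal flat section equals $S_\phi$ for some $g$-twisted trace $\phi$ on $\sE$.
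\end{prop}

\begin{proof}
Write $S=\sum S_\la s^\la$ with $S_\la\in V^*[\log s_1,\dots,\log s_r]$. By Definition~\ref{def:formalblock}(1), the series $S_\la(Y[a,z]b)$ have coefficients in $K$, so the formulas for $a_n\cdot S_\la$ and $S_\la\cdot a_n$ make sense. The relation \eqref{eq:formal} becomes
\begin{equation}\label{eq:key}
S_{\la+\deg a_n}\cdot a_n=\chi(\beta)\,a_n\cdot S_\la\qquad(a\in V^{(\beta)}).
\end{equation}
The function $\re\hgt$ is bounded below on the support of $S$. So \eqref{eq:key} shows that $a_n\cdot S_\la=0$ for $n\gg0$, and that $S_\la\cdot a_n=0$ for $n\ll0$. These are bounds on pole orders which do not depend on $b$. Hence all coefficients of $S_\la$ lie in $\CR$.

By Definition~\ref{def:formalblock}(2) and \eqref{eq:key},
\[
\Bigl(\la_j+\frac{\partial}{\partial\log s_j}\Bigr)S_\la=S_\la\cdot H_j=H_j\cdot S_\la .
\]
Let $\psi_\la\in\CR$ be the constant term of the polynomial $S_\la$. The last equation shows that $\psi_\la$ is a generalised eigenvector of $H$ of weight $\la$, and that $S_\la s^\la=s^H\cdot\psi_\la$.

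By \eqref{eq:key} and Lemma~\ref{lem:regular}, a word $X$ of degree $\la-\mu$ satisfies
\begin{equation}\label{eq:key2}
\psi_\la\cdot X=g(X)\cdot\psi_\mu .
\end{equation}
So every weight of the submodule of $\CR$ generated by $\psi_\mu$ lies in the support of $S$, and this submodule belongs to $\OO$. We may therefore define
\[
\phi_\la(Z)=\varepsilon(Z\cdot\psi_\la)\qquad\text{for } Z\in\CU(\la,\la).
\]
For words $X$ and $Z$ of degrees $\la-\mu$ and $\mu-\la$, equations \eqref{eq:eps} and \eqref{eq:key2} give
\[
\phi_\la(XZ)=\varepsilon\bigl(Z\cdot(\psi_\la\cdot X)\bigr)=\varepsilon\bigl(Zg(X)\cdot\psi_\mu\bigr)=\phi_\mu(Zg(X)).
\]
Thus $(\phi_\la)$ is a trace family.

It remains to compare $S$ with $S_\phi$. We have $S(h_0^ib)=\res_zS(Y[h^i,z]b)=0$ by Lemma~\ref{lem:formal}(2), so $S$ vanishes in nonzero charge. Let $u\in V^{(0)}$ and $F=S(Y[u,z]\vac)$. Since $F$ has no pole at $x=1$, we have $F_n^0=F_n^\infty$. We also have $F_n^0=q^{-n}F_n^\infty$, so $F$ is independent of $x$. Its value at $z=0$ is $S(u)$. Therefore
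\[
S(u)=F_0^0=\sum_\la\varepsilon(u_0\cdot S_\la)s^\la=\sum_\la\phi_\la(u_0s^H)=S_\phi(u).\qedhere
\]
\end{proof}

\begin{thm}\label{thm:main}
Let $V$ be a finitely strongly generated conformal vertex algebra with commuting currents $h^1,\dots,h^\ell$, and let $\CH^r\to B$ be an adapted sector. For every $g$-twisted trace $\phi$ on $\sE$, the series $S_\phi(u)$ converge absolutely and locally uniformly on $\CH^r$, and define a flat section. For every $t\in\CH^r$, with image $(\al,\tau)\in B$, the map
\[
\{\text{$g$-twisted traces on $\sE$}\}\longrightarrow\CC(\al,\tau),\qquad\phi\longmapsto S_\phi(-,t),
\]
is an isomorphism of finite dimensional vector spaces.
\end{thm}

\begin{proof}
By Propositions~\ref{prop:isblock} and~\ref{prop:exhaust}, twisted traces correspond bijectively to formal flat sections. These correspond to flat sections over $\CH^r$ by Proposition~\ref{prop:formal}, and hence to blocks at $t$ by Proposition~\ref{prop:bundle}.
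\end{proof}

The standard sector gives Theorem~\ref{thm:2}, apart from its last sentence, which is proved in Section~\ref{sec:modularity}. The sector with $\ell=0$ and $r=d_1=1$ gives Theorem~\ref{thm:3}(1). The sectors of Lemma~\ref{lem:sectors}(2) give Theorem~\ref{thm:3}(2).

We can now say when ordinary traces suffice.

\begin{cor}\label{cor:ordinary}
Suppose that $\eta=0$ and that $\sA$ is finite dimensional. Then $\OO$ has finitely many simple objects, and their trace functions are linearly independent at each point of the sector. They form a basis of $\CC(\al,\tau)$ if and only if $\operatorname{rad}\sE\subset[\sE,\sE]$. This condition holds if $\sA$ is semisimple.
\end{cor}

\begin{proof}
The algebra $\sE$ is finite dimensional by Proposition~\ref{prop:findim}. For a simple $W\in\OO$, the trace family $(\tr_{W_\la})_\la$ corresponds to the character of the associated simple $\sE$-module. These characters form a basis of the symmetric functionals which vanish on $\operatorname{rad}\sE$. This proves all but the last assertion.

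Let $\sA$ be semisimple and let $(\phi_\la)$ be a nonzero trace family. Choose $\mu$ with $\phi_\mu\neq0$ and $\re\hgt\mu$ minimal. Let $M$ be the quotient of $P(\mu)$ by the submodule generated by the weight spaces with smaller $\re\hgt$. Then $M_\mu$ is the quotient of the algebra $\CU(\mu,\mu)$ by the ideal spanned by the operators which factor through such weights, and $\phi_\mu$ vanishes on this ideal by \eqref{eq:family}. Since $0\neq M_\mu\subset\Omega(M)$, we have $\mu\in\Sigma$, and the weights of $M$ lie in $\mu+\N^r$. The algebra $M_\mu$ is the image of $\sA$ in $\en(M_\mu)$, so it is semisimple, and $\phi_\mu$ is a combination of characters of its simple modules. Each of these is $W_\mu$ for a simple quotient $W$ of $M$. Subtracting the corresponding trace families kills $\phi_\mu$, and otherwise changes only components with larger $\re\hgt$. As $\Sigma$ is finite, this process terminates.
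\end{proof}

For the standard sector, $\Omega(M)_\la$ is the subspace of lowest conformal weight and highest charge in the module that it generates. So $\sA$ is a quotient of the stable Zhu algebra $A^{\mathrm{stab}}(V)$ of \cite[Section 7.1]{AEL}. Corollary~\ref{cor:ordinary} thus contains the spanning theorem of \cite[Section 7.2]{AEL}, where $A^{\mathrm{stab}}(V)$ is taken to be finite dimensional and semisimple.

\section{Modularity}\label{sec:modularity}

For one current, the equivariance of the connection is verified in \cite[Section 8 and Appendix A]{AEL}. We give a short proof for any $\ell$. To an element of $SL_2(\Z)$ or of $\Z^\ell\times\Z^\ell$ we attach a map $(\al,\tau)\mapsto(\hat\al,\hat\tau)$ and functions $j$, $k$, $\rho$ on $B$, as follows:
\[
\begin{array}{c|c|c|c|c}
&(\hat\al,\hat\tau)&j&k&\rho\\ \hline
\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)&\bigl(\al/j,\ (a\tau+b)/j\bigr)&c\tau+d&c\al/j&c\langle\al,\al\rangle/(2j)\\
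(m,n)&(\al+m\tau+n,\ \tau)&1&-m&-\langle m,\al\rangle-\langle m,m\rangle\tau/2
\end{array}
\]
In this section $c$ denotes a matrix entry. Put $G=e^{h^k_{[1]}}j^{L_{[0]}}$.

\begin{prop}\label{prop:Jacobi}
If $S$ is a flat section over an open subset of $B$, then so is the family $\hat S$ defined by
\[
\hat S(u,\hat\al,\hat\tau)=e^{2\pi i\rho}S(Gu,\al,\tau).
\]
\end{prop}

\begin{proof}
The operator $G$ preserves charge. For $v\in V^{(\beta)}$ the commutator formula gives
\begin{equation}\label{eq:conj}
G\,v[f]\,G^{-1}=j^{-1}(Gv)\bigl[e^{(\beta\cdot k)z}f(z/j)\bigr].
\end{equation}
If $f$ is a section of charge $\beta$ over $(\hat\al,\hat\tau)$, then $e^{(\beta\cdot k)z}f(z/j)$ is one over $(\al,\tau)$. In the first case this follows from $1/j=a-c\hat\tau$ and $\tau/j=d\hat\tau-b$, and in the second it is immediate. So $\hat S$ is a family of blocks.

Constants are sections of charge $0$, so in \eqref{eq:flat} we may replace $\zeta$ by the odd function $\zeta_\tau=\zeta-\frac12$. It then suffices to prove that
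\begin{equation}\label{eq:gauge}
G\,(d\hat\tau\,\tom+h^{d\hat\al})[\zeta_{\hat\tau}]\,G^{-1}=(d\tau\,\tom+h^{d\al})[\zeta_\tau]+\frac1{2\pi i}\,dG\,G^{-1}+d\rho .
\end{equation}
We have $G\tom=j^2(\tom+h^k+\frac12\langle k,k\rangle\vac)$ and $Gh^\mu=j(h^\mu+\langle k,\mu\rangle\vac)$. In both cases
\[
d\hat\tau=d\tau/j^2,\qquad d\hat\al=(d\al-k\,d\tau)/j,\qquad d\rho=\langle k,d\al\rangle-\tfrac12\langle k,k\rangle d\tau .
\]
Therefore $G(d\hat\tau\,\tom+h^{d\hat\al})=d\tau\,\tom+h^{d\al}+d\rho\vac$. In the second case $G$ is constant and $\hat\tau=\tau$, so \eqref{eq:gauge} follows from \eqref{eq:conj}. In the first case
\[
j^{-1}\zeta_{\hat\tau}(z/j)=\zeta_\tau(z)+\frac{cz}{2\pi ij},
\]
since both sides are odd and have the same polar parts and quasi-periods. By \eqref{eq:conj}, the last term contributes $\frac{c}{2\pi ij}(d\tau\,L_{[0]}+h^{d\al}_{[1]})$ to the left side of \eqref{eq:gauge}. On the other hand
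\[
dG\,G^{-1}=h^{dk}_{[1]}+\frac cj\,d\tau\,(L_{[0]}+h^k_{[1]})=\frac cj\,(d\tau\,L_{[0]}+h^{d\al}_{[1]}),
\]
which proves \eqref{eq:gauge}.
\end{proof}

If $V$ is stably quasi-lisse, the flat sections form a local system on the Jacobi-invariant set $B^\circ$, by Proposition~\ref{prop:bundle}. This local system is invariant by Proposition~\ref{prop:Jacobi}. For $\ell=1$ its sections over $B^+$ are exactly the $S_\phi$, by Theorem~\ref{thm:main}. This completes the proof of Theorem~\ref{thm:2}. We make no claim about the monodromy around $B\setminus B^\circ$.

\section{Examples}\label{sec:examples}

\subsection{Quasi-lisse affine vertex algebras}

Let $V=L_k(\g)$ be quasi-lisse, with $k$ non-critical but not necessarily admissible. Take a Chevalley basis of $\g$ as generators. As currents take either $h=\rho^\vee$, with $N$ the height of the highest root $\theta=\sum\theta_i\beta^{(i)}$, or all the fundamental coweights. Here the $\beta^{(i)}$ are the simple roots. In the second case we use the sector
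\[
\tau=t_0+\sum_i\theta_it_i,\qquad\al_i=-t_i .
\]
The degree of a mode of a root vector is then, up to sign, the coordinate vector of an affine root in the basis of simple affine roots. So the $\beta_i$ are small.

In both cases $R_V(Q_0)$ is generated by the Cartan subalgebra, so its bracket is zero. It has finitely many leaves by Proposition~\ref{prop:fixed}, so it is finite dimensional. Hence $\sE$ is finite dimensional, and all charged conformal blocks on the sector are pseudo-trace functions on one module of finite length with finite dimensional weight spaces.

\subsection{The vertex algebra $L_{-2}(D_4)$}

We show that pseudo-traces cannot be avoided. The vertex algebra $V=L_{-2}(D_4)$ is quasi-lisse \cite{AM}. Take $h=\rho^\vee$ and $N=5$. The character $\operatorname{ch}(\al,\tau)=S_V(\vac,\al,\tau)$ converges for $N|\im\al|<\im\tau$. By \cite{AK}, $\operatorname{ch}(0,\tau)$ is a nonzero multiple of $\partial_\tau E_4/\eta(\tau)^{10}$, where $E_4$ is the Eisenstein series and $\eta(\tau)$ now denotes the Dedekind function. So $\operatorname{ch}(0,-1/\tau)$ is a nonzero multiple of
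\[
F(\tau)=\frac{\tau\,\partial_\tau E_4+4E_4}{\eta(\tau)^{10}} .
\]
The translation $T:\tau\mapsto\tau+1$ acts on the span of $F$ and $\operatorname{ch}(0,\tau)$ by a nontrivial Jordan block.

Suppose that the trace functions of irreducible stable modules spanned the blocks on $B^+$. They are eigenvectors of $T$, so some polynomial $p(T)$ with simple roots would kill all flat sections over $B^+$. Let $\tau$ range over a compact horizontal segment of length greater than $\deg p$, and let $\al=\epsilon e^{-i\varphi}$ with $\varphi>0$ small and fixed. For small $\epsilon>0$, both $(\al,\tau)$ and $(\al/\tau,-1/\tau)$ lie in $B^+$. By Proposition~\ref{prop:Jacobi}, on this connected set the function $e^{-\pi i\langle\al,\al\rangle/\tau}\operatorname{ch}(\al/\tau,-1/\tau)$ is the value on $\vac$ of a flat section over $B^+$. Letting $\epsilon\to0$ we obtain $p(T)F=0$, a contradiction.

\subsection{The vertex algebra $L_{-4/3}(\sll_2)$}

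Finally we show that infinite dimensional weight spaces cannot be avoided. Let $V=L_{-4/3}(\sll_2)$, which is quasi-lisse \cite{AK}, and let $\ell=0$. Every ordinary $V$-module is a direct sum of copies of $V$ \cite{AdM}. So on any module in $\OO$ with finite dimensional weight spaces, the eigenvalues of $L_0-c/24$ lie in $\frac14+\Z$. The character of $V$ is $\eta(3\tau)^3/\eta(\tau)^3$ \cite{KW}. By Proposition~\ref{prop:Jacobi} there is a flat section whose value on $\vac$ is
\[
\eta(\tau/3)^3/\eta(\tau)^3=q^{-1/12}(1-3q^{1/3}+\cdots).
\]
It is not a combination of traces or pseudo-traces on such modules. By Theorem~\ref{thm:3} it is nevertheless a pseudo-trace function on $P$.

\begin{rem}
Consider $L_{-4/3}(\sll_2)\otimes L_1(\sll_2)$, with the current $\rho^\vee$ of the second factor. Its stable modules in the sense of \cite{AEL}, which have finite dimensional weight spaces by definition, form a semisimple category with two simple objects. By the computation above, their trace functions do not span the charged conformal blocks. The rationality hypothesis of \cite[Theorem 1.2]{AEL} should therefore be read in the form in which it is used in the proof there, namely that $A^{\mathrm{stab}}(V)$ is finite dimensional and semisimple.
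\end{rem}

\end{document}
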